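\documentclass[a4paper,10pt,leqno]{amsart}

\title{Simultaneous resolutions and fibrations of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{enumerate,amssymb,amsmath}
\usepackage[arrow,matrix]{xy}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}

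\begin{document}

\begin{abstract}
A Hurewicz fibration between closed topological manifolds, with fibers of dimension at least five, is a uniform limit of fiber bundle projections. There is no restriction on the dimension of the base. The proof resolves the singularities of all fibers simultaneously. It rests on a parametrized form of Quinn's uniqueness theorem: in dimensions at least five, the resolution of a resolvable homology manifold is unique up to weakly contractible choice.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are three classical senses in which a map between closed topological manifolds can be said to fiber:
\begin{equation}\label{intro:three}
\text{bundle projection}\;\Longrightarrow\;\text{fibration}\;\Longrightarrow\;\text{approximate fibration}.
\end{equation}
(Throughout, a fibration is a Hurewicz fibration.) The fibering problem asks whether a given map is homotopic to one of these. It has been studied at length for the two outer notions; see \cite{FLS10,Steimle12} for bundles and \cite{FLS18} for approximate fibrations. Approximate fibrations are much more flexible than bundles. For instance, Steimle \cite{Steimle11} proved that every fibration with homotopy finite fibers over a finite complex is equivalent to an approximate fibration with compact ENR total space. Between closed manifolds there are approximate fibrations which cannot be approximated by bundle projections \cite{CF83}.

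The purpose of this paper is to determine where the middle notion in \eqref{intro:three} belongs. Raymond \cite{Raymond} showed that the fibers of a fibration between manifolds are homology manifolds. He proved local triviality for compact fibers of dimension at most two and conjectured it in general. Chapman and Ferry \cite{CF79} proved it if all fibers are closed manifolds of dimension at least five. But the fibers may be singular, and Husch \cite{Husch} gave a counterexample to the conjecture. Our main result says that the conjecture becomes true after an arbitrarily small perturbation.

\begin{theorem}\label{intro:main}
Let $p\colon M\to B$ be a fibration between closed connected topological manifolds, where $\dim M-\dim B\geq5$. Then there is a homotopy $p_t\colon M\to B$, $t\in[0,1]$, such that $p_0=p$ and such that $p_t$, for every $t>0$, is the projection of a locally trivial bundle whose fiber is a closed manifold.
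\end{theorem}

\begin{corollary}
Let $M$ and $B$ be as above. A map $M\to B$ is homotopic to a fibration if and only if it is homotopic to the projection of a bundle of closed manifolds. It is a uniform limit of fibrations if and only if it is a uniform limit of such projections.
\end{corollary}

Thus every obstruction to fibering a manifold, stable or unstable, is already an obstruction to the homotopy lifting property. We deduce Theorem \ref{intro:main} by resolving the fibers.

\begin{definition}
A \emph{resolution} of a compact ENR $X$ is a cell-like map $r\colon N\to X$ from a closed topological manifold. If there is one with $\dim N=d$, we call $X$ a \emph{resolvable homology $d$-manifold}.
\end{definition}

\begin{theorem}\label{intro:simultaneous}
Let $p\colon E\to B$ be a fibration between compact ENRs whose fibers are resolvable homology $d$-manifolds, $d\geq5$. Then there is a commutative diagram
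\[\xymatrix{
\hat E \ar[rr]^\rho \ar[rd]_q && E \ar[ld]^p\\
 & B
}\]
where $q$ is a bundle of closed $d$-manifolds and $\rho$ is cell-like. If $(\hat E',q',\rho')$ is another such diagram, then for every $\eps>0$ there is a bundle isomorphism $u\colon\hat E\to\hat E'$ such that $\rho'u$ is $\eps$-close to $\rho$.
\end{theorem}

If $B$ is a point, this is Quinn's theorem on the uniqueness of resolutions \cite{QuinnI}. The passage to an arbitrary base needs the following version with parameters, which is the heart of the paper. Denote by $\Res(N,X)$ the space of cell-like maps $N\to X$.

\begin{theorem}\label{intro:contractible}
Let $r\colon N\to X$ be a resolution, $\dim N\geq5$.
\begin{enumerate}[(i)]
\item For all $k\geq0$ and $\eps>0$ there is $\delta>0$ with the following property. Every family of homeomorphisms $h$ of $N$ with $rh$ $\delta$-close to $r$, parametrized by a compact polyhedron of dimension at most $k$, can be deformed to the identity through homeomorphisms $h$ with $rh$ $\eps$-close to $r$.
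\item The map $\Homeo(N)\to\Res(N,X)$, $h\mapsto rh$, is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

If $X$ is a manifold, Theorem \ref{intro:contractible} follows from the work of Edwards--Kirby \cite{EK}, Siebenmann \cite{Siebenmann} and Hughes \cite{Hughes}, which depends on Euclidean charts in $X$. In general $X$ need not have a single manifold point \cite{DW}. Controlled pseudoisotopy theory \cite{QuinnIV} allows such control spaces, but it is a stable theory, and so it addresses values of $k$ which are small compared with $\dim N$. The closest earlier result in all degrees is due to Galatius and Randal-Williams \cite{GRW}. They showed that the group of homeomorphisms of a compact contractible manifold of dimension at least six, relative to the boundary, is weakly contractible; Krannich and Kupers \cite{KK} added dimension five. This corresponds to the case where $X$ has an isolated conical singularity.

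Fibers of dimension three and four are not treated here, and the finite-dimensionality of the base is used in an essential way.

To sketch the proof of Theorem \ref{intro:contractible}, embed $X$ into $\IR^n$. We contract families which are supported over a thin neighborhood of a $j$-dimensional plane, by induction on $j$. For $j=0$ the family is supported near one point inverse of $r$. Here we follow the embedding calculus strategy of \cite{GRW}, replacing the contractible manifold by a long chain of null-homotopic inclusions. For the inductive step we \emph{truncate} a homeomorphism along a hyperplane: we keep it on one side and replace it by the identity on the other. A single homeomorphism can be truncated by Quinn's method. Two truncations differ by a homeomorphism supported near a plane of lower dimension, so by induction whole families can be truncated. Sweeping the hyperplane across $X$ then gives the contraction. The sweep takes a large number of steps, but the errors of the individual steps do not add up.

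Section \ref{section:celllike} collects what we need about a single resolution. Section \ref{section:local} treats families supported near a point inverse, and section \ref{section:truncation} carries out the induction, proving Theorem \ref{intro:contractible}(i). Theorems \ref{intro:simultaneous} and \ref{intro:contractible}(ii) are proven in section \ref{section:resolution}, and Theorem \ref{intro:main} in section \ref{section:manifolds}.

\section{Cell-like maps}\label{section:celllike}

All compact spaces carry metrics, and mapping spaces have the compact-open topology. A map $f\colon Y\to X$ is an \emph{$\eps$-equivalence} if there are a map $g\colon X\to Y$, a homotopy $fg\simeq\id$ whose tracks have diameter less than $\eps$, and a homotopy $gf\simeq\id$ whose tracks have $f$-images of diameter less than $\eps$. Cell-like maps are understood to be surjective.

\begin{fact}[see \cite{Lacher,Haver,Daverman}]\label{fact:celllike}
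A map between compact ENRs is cell-like if and only if it is an $\eps$-equivalence for every $\eps>0$. A finite-dimensional metrizable cell-like image of a compact ENR is an ENR. If $r\colon N\to X$ is a resolution, then:
\begin{enumerate}[(i)]
\item $r\colon r\inv(O)\to O$ is a homotopy equivalence for every open $O\subset X$.
\item For every $\gamma>0$ there is $\delta>0$ such that any two maps $u,u'\colon N\to N$, with $ru$ and $ru'$ being $\delta$-close, are joined by a homotopy which is stationary where $u=u'$ and whose tracks have $r$-images of diameter less than $\gamma$.
\end{enumerate}
\end{fact}

We use the deformation theorem of Edwards and Kirby in the following standard form.

\begin{fact}[{\cite[Theorem 5.1]{EK}}]\label{fact:EK}
Let $N$ be a closed manifold, $U\subset N$ open and $C\subset U$ compact. On a neighborhood of the inclusion in the space of embeddings $U\to N$ there is a continuous map $e\mapsto w(e)\in\Homeo(N)$ which sends the inclusion to the identity and satisfies $w(e)\vert_C=e\vert_C$.
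\end{fact}

The next statement is Quinn's uniqueness theorem, formulated for $\delta$-equivalences. We recall the argument from \cite[\S3]{QuinnI}.

\begin{proposition}\label{prop:approximation}
Let $r\colon N\to X$ be a resolution, $d=\dim N\geq5$. For every $\eps>0$ there is $\delta>0$ such that for every $\delta$-equivalence $f\colon N'\to X$ from a closed $d$-manifold there is a homeomorphism $g\colon N'\to N$ with $rg$ $\eps$-close to $f$.
\end{proposition}

\begin{proof}
In this proof, ``small'' means bounded by a quantity which is independent of $N'$ and $f$ and tends to zero with $\delta$.

By theorems of Edwards and Daverman, $X\times\IR^2$ is a manifold \cite[\S26]{Daverman}. Hence $X\times T^2$ is a closed manifold. The $\alpha$-approximation theorem \cite{CF79} says that a $\delta$-equivalence from a closed manifold to a fixed closed manifold of the same dimension $\geq5$ is at small distance from a homeomorphism. Applying it to $f\times\id$ and to $r\times\id$, we obtain a homeomorphism $N'\times T^2\to N\times T^2$ which commutes with the maps to $X\times T^2$ up to a small error.

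We remove the two circles in turn. Let $(N_0,N_1,Y)$ be first $(N'\times S^1,N\times S^1,X\times S^1)$ and then $(N',N,X)$. We are given a homeomorphism $N_0\times S^1\to N_1\times S^1$ with small error over $Y\times S^1$. It lifts to a homeomorphism $G\colon N_0\times\IR\to N_1\times\IR$ with small error over $Y\times\IR$. Let $Z$ be the compact region between $G(N_0\times0)$ and $N_1\times1$. Collapsing the half-lines $G(x\times(-\infty,0])$ and $y\times[1,\infty)$ retracts $N_1\times\IR$ onto $Z$. Composing this retraction with the deformations along the lines of either product structure, we see that $Z$ deformation retracts onto each of its two ends, with tracks that are small in $Y$. Moreover $N_1\to Y$ is cell-like. So, in Quinn's terminology, $Z$ is a $(\delta',1)$-connected $(\delta',h)$-cobordism over $Y$, with $\delta'$ small. By the thin $h$-cobordism theorem \cite[Theorem 2.7]{QuinnI}, such a cobordism of dimension $\geq6$ has a product structure whose lines are small in $Y$. This gives a homeomorphism $N_0\to N_1$ with small error over $Y$.
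\end{proof}

\section{Homeomorphisms supported near a point inverse}\label{section:local}

Throughout this section we fix $d\geq5$ and $k\geq0$, and $P$ is a compact polyhedron of dimension at most $k$. Families are parametrized by $P$. A family in a pointed space is \emph{null} if it is freely homotopic to the constant family at the base point.

\begin{proposition}\label{prop:local}
There is a number $L=L(d,k)$ with the following property. Let $U_0\subset\dots\subset U_L$ be open subsets of a $d$-manifold without boundary, such that each inclusion $U_i\to U_{i+1}$ is null-homotopic. Then every family of homeomorphisms supported in a compact subset of $U_0$ can be deformed to the identity through homeomorphisms supported in a compact subset of $U_L$.
\end{proposition}

The proof will take place in the following situation. We are given compact connected smooth $d$-manifolds
\begin{equation}\label{eq:chain}
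V_0\subset V_1\subset\dots\subset V_\ell=V,
\end{equation}
where $V$ is parallelizable and each $V_i$ with $i<\ell$ is contained and null-homotopic in $\inte V_{i+1}$. We are also given a smooth closed $d$-disc $D\subset\inte V_0$. Put
\[W=\inte V-\inte D,\qquad W_i=\inte V_i-\inte D.\]
Write $C_j(-)$ for the space of subsets with exactly $j$ elements. Let $Z^j_i\subset C_j(W)$ be the open set of those subsets which meet $W_i$. In particular $Z_i^1=W_i$.

\begin{lemma}\label{lem:cohomology}
For each $j\geq1$ there is $c=c(d,k,j)$ such that, for every local system $\cala$ on $C_j(\inte V)$ and all $i$ with $i+c<\ell$, the map
\[H^*_c(P\times Z^j_i;\cala)\to H^*_c(P\times Z^j_{i+c};\cala)\]
in cohomology with compact supports is zero.
\end{lemma}

\begin{proof}
Call a sequence $A_0\to\dots\to A_{\ell-1}$ of graded abelian groups \emph{negligible} if all composites of $c$ consecutive maps vanish, for some $c$ depending only on $d$, $k$ and $j$. This property passes to subquotients and extensions. So it has the two-out-of-three property in long exact sequences. It also passes from the $E_2$-terms of first quadrant spectral sequences to the abutments, provided the latter vanish above degree $k+jd$. That will always be the case.

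First let $A$ be a constant coefficient group. Poincar\'e duality in $\inte V_i$ and the exact sequence of the open subset $\inte D$ give natural isomorphisms
\[H^s_c(W_i;A)\cong\tilde H_{d-s}(V_i;A).\]
Hence each map $H^*_c(W_i;A)\to H^*_c(W_{i+1};A)$ is zero.

Now let $\cala$ be a local system on $V^j$. For a non-empty set $S\subset\{1,\dots,j\}$, let $Y_i^S\subset W^j$ consist of the tuples with $x_s\in W_i$ for all $s\in S$. Singling out one $s\in S$, write $P\times Y^S_i=W_i\times R$. On $W_{\ell-1}\times R$ the system $\cala$ is pulled back from $R$, because $V_{\ell-1}\to V$ is null-homotopic. So each inclusion $W_a\times R\to W_{a+1}\times R$ with $a+1<\ell$ induces zero on the $E_2$-term of the Leray spectral sequence, with compact supports, of the projection to $R$. This term has at most $d+1$ non-zero rows. Therefore
\[H^*_c(W_i\times R;\cala)\to H^*_c(W_{i+d+1}\times R;\cala)\]
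is zero. As $W_{i+d+1}\times R\subset P\times Y^S_{i+d+1}$, the groups $H_c^*(P\times Y_i^S;\cala)$ form a negligible sequence. By Mayer--Vietoris the same holds for the union $Y_i$ of the sets $Y_i^{\{s\}}$, whose intersections are the $Y_i^S$.

Filter $Y_i$ by the closed subsets of tuples with at most $a$ distinct entries. The $a$-th stratum is a disjoint union of copies of the ordered version $\tilde Z^a_i$ of $Z^a_i$, and on each copy the coefficients are restricted from $V^a$. The top stratum is $\tilde Z_i^j$. By induction on $j$ and the exact sequences of the filtration, the groups $H^*_c(P\times\tilde Z^j_i;\cala)$ form a negligible sequence.

Finally let $\cala$ be a local system on $C_j(\inte V)$. Its pull-back to the ordered configuration space extends to $V^j$, since the diagonals have codimension at least three. The claim now follows from the spectral sequence
\[H^a\bigl(\Sigma_j;H^b_c(P\times\tilde Z^j_i;\cala)\bigr)\Longrightarrow H^{a+b}_c(P\times Z^j_i;\cala).\qedhere\]
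\end{proof}

If a fibration has a preferred section, the \emph{support} of another section is the closure of the set where the two differ.

\begin{corollary}\label{cor:sections}
For each $j\geq1$ there is $c'=c'(d,k,j)$ with the following property. Let $\xi$ be a fibration over $C_j(\inte V)$ with a preferred section, whose fibers are connected simple spaces, and let $i+c'<\ell$. Then every family of sections over $C_j(W)$ which is supported in a compact subset of $Z^j_i$ is null, by a homotopy supported in a compact subset of $Z^j_{i+c'}$.
\end{corollary}

\begin{proof}
Regard the family as one section over $P\times C_j(W)$. Suppose that it lifts to the fiberwise $(t-1)$-connected cover of $\xi$, with compact support in $P\times Z_a^j$. The obstruction to lifting it to the $t$-connected cover lies in $H^t_c(P\times Z^j_a;\pi_t)$, where $\pi_t$ is the local system of homotopy groups of the fibers. By Lemma \ref{lem:cohomology} it vanishes after replacing $a$ by $a+c$. After the step $t=k+jd$ the section is null for dimension reasons. So $c'=(k+jd)c$ will do.
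\end{proof}

We will apply the Corollary to the section spaces which occur in smoothing theory and in embedding calculus.

\begin{fact}[{\cite[Essays IV and V]{KS}}]\label{fact:smoothing}
Let $Y$ be a manifold without boundary of dimension $d\geq5$. If its tangent microbundle is trivial, then $Y$ is smoothable. Suppose that $Y$ is smooth and $A\subset Y$ is closed. Then the space of smooth structures on $Y$ which are standard near $A$ is weakly equivalent, naturally in $A$, to the space of sections, standard near $A$, of a fibration over $Y$ with fiber $\mathrm{Top}(d)/O(d)$. This fiber is simply connected. (A family of smooth structures over a simplex $\Delta$ is a smooth structure on $\Delta\times Y$ for which the projection to $\Delta$ is a submersion.)
\end{fact}

For an open set $U\subset V$ containing $\partial V$, let $F(U)$ be the space of smooth embeddings $U\to V$ which agree with the inclusion near $\partial V$. It is pointed by the inclusion.

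\begin{fact}[{\cite[\S\S8--10]{Weiss}, \cite[5.1]{GW}, \cite{GK}}]\label{fact:calculus}
There is a tower of functors $\dots\to T_2F\to T_1F$ under $F$ with the following properties. The equivalences are natural in $U$.
\begin{enumerate}[(i)]
\item $T_1F(U)$ is equivalent to the space of fiberwise isomorphisms $TU\to TV$ which are standard near $\partial V$. The map from $F(U)$ is the derivative.
\item For $j\geq2$ the homotopy fiber $L_jF(U)$ of $T_jF(U)\to T_{j-1}F(U)$ is equivalent to the space of those sections of a fibration $\xi_j$ over $C_j(U-\partial V)$ which are standard near the fat diagonal and near the configurations that meet $\partial V$. The fibration $\xi_j$ is defined over all of $C_j(\inte V)$. Its fiber over $S$ is the total homotopy fiber of the cube $R\mapsto\Emb(R,\inte V)$, $R\subset S$, and is simply connected (see also \cite[\S2]{GRW}).
\item If $U$ is built from a collar of $\partial V$ with handles of index at most $d-3$, then $F(U)\to T_jF(U)$ is $(j+4-d)$-connected.
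\end{enumerate}
\end{fact}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $h=(h_y)_{y\in P}$ be the family. The tangent microbundle of $U_{L-1}$ is trivial, since $U_{L-1}\to U_L$ is null-homotopic. So we may choose a smooth structure $\sigma$ on $U_{L-1}$. The image of a null-homotopy of a compact set is compact and connected. Hence we find compact connected smooth submanifolds $V_i\subset U_{i+1}$ of codimension zero, for $0\leq i\leq L-2$, such that $h$ is supported in $\inte V_0$ and each $V_i$ is contained and null-homotopic in the interior of the next. Put $\ell=L-4$ and choose a disc $D\subset\inte V_0$. Then $V=V_\ell$ is parallelizable, and we are in the situation \eqref{eq:chain}.

The indices $i$ which occur in the first two steps below are bounded in terms of $d$ and $k$. We take $L$ so large that they are all less than $\ell$.

\smallskip
\emph{Step 1: Making $h$ smooth outside a disc.}
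By Fact \ref{fact:smoothing}, the structures $h_y^*\sigma$ correspond to a family of sections over $\inte V$ with compact support in $\inte V_0$. By Corollary \ref{cor:sections} with $j=1$, its restriction to $W$ is null by a homotopy with compact support in some $W_i$. Extend this homotopy over $D$, and let $D'\subset\inte V_0$ be a slightly larger disc. Applying Fact \ref{fact:smoothing} again, we obtain a family of smooth structures $\sigma_{y,t}$, $t\in[0,1]$, standard outside $V_i$, such that $\sigma_{y,0}=h_y^*\sigma$ and $\sigma_{y,1}$ is standard near $V-\inte D'$.

This family is a smooth bundle over $P\times[0,1]$, which is a product outside $V_i$. Trivializing it in the direction of $[0,1]$ gives diffeomorphisms
\[g_{y,t}\colon(V,\sigma_{y,t})\to(V,\sigma_{y,0})\]
supported in $\inte V_{i+1}$, with $g_{y,0}=\id$. The homotopy $h_yg_{y,t}$ ends at a family of homeomorphisms which restricts to a family of $\sigma$-smooth embeddings near $V-\inte D'$.

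We replace $h$ by this family and $D$ by $D'$, and we renumber the chain so that it begins with $V_{i+1}$. Thus $h$ is again supported in $\inte V_0$.

\smallskip
\emph{Step 2: For $j\leq k+d-3$, the restriction of $h$ is null in $T_jF(V-D)$.}
For $i<\ell$ put
\[\Phi_j(i)=\hofib\bigl(T_jF(V-D)\to T_jF(V-V_i)\bigr).\]
There are commuting maps $\Phi_j(i)\to\Phi_j(i+1)$ and $\Phi_j(i)\to\Phi_{j-1}(i)$. As $h$ is the identity outside $V_0$, it defines compatible families $x_j$ in $\Phi_j(0)$. We show by induction on $j$ that $x_j$ becomes null in $\Phi_j(i)$, for some $i$ depending only on $d$, $k$ and $j$. In the section spaces of Fact \ref{fact:calculus} we may replace $V-D$ by $V-\inte D$, as the two differ only by a collar inside $V_0$.

For $j=1$, use a framing of $V$ to view $x_1$ as the family of maps
\[(h,dh)\colon V-\inte D\to V\times GL_d^+(\IR).\]
The second component is null by Corollary \ref{cor:sections}. For the first, put $A=V_0-\inte D$. Then $h$, the inclusion and the constant homotopy on $\partial V_0$ define a map
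\[P\times\bigl(A\times\{0,1\}\cup\partial V_0\times[0,1]\bigr)\to V_0.\]
It is null-homotopic in $V_1$, so it extends to a map $P\times A\times[0,1]\to V_1$. Hence the first component is homotopic to the inclusion relative to $V-V_0$.

Let $j\geq2$, and suppose that $x_{j-1}$ is null in $\Phi_{j-1}(i)$. Then the image of $x_j$ in $\Phi_j(i)$ lifts to the homotopy fiber of $\Phi_j(i)\to\Phi_{j-1}(i)$, which is
\[\Psi_j(i)=\hofib\bigl(L_jF(V-D)\to L_jF(V-V_i)\bigr).\]
By Fact \ref{fact:calculus}(ii), the lift is a family of sections of $\xi_j$ over $C_j(W)$, together with a null-homotopy over the configurations disjoint from $V_i$. Choose a function from the $j$-th symmetric power of $V$ to $[0,1]$ which is supported in the configurations disjoint from $V_i$ and equals $1$ near those disjoint from $\inte V_{i+1}$. Run the null-homotopy up to the time given by this function. This represents the image of our lift in $\Psi_j(i+1)$ by sections supported in a compact subset of $Z^j_{i+1}$, together with the constant null-homotopy. By Corollary \ref{cor:sections} it is null in $\Psi_j(i+1+c')$. So $x_j$ is null in $\Phi_j(i+1+c')$, which completes the induction.

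\smallskip
\emph{Step 3: Moving the support into a $2$-handlebody.}
Choose a handle decomposition of $V$, ordered by index, in which $D$ lies in the interior of a $0$-handle. Let $T\subset\inte V$ be the union of the handles of index at most $2$. Dually, $V-T$ is built from a collar of $\partial V$ with handles of index at most $d-3$. For $j=k+d-3$ the map $F(V-T)\to T_jF(V-T)$ is therefore $(k+1)$-connected. By Step 2 and naturality, the restriction of $h$ is null in $F(V-T)$.

Let $T'$ be the union of $T$ with a closed exterior collar. By the smooth isotopy extension theorem, applied to $V-\inte T'$, the family $h$ can be deformed relative to $\partial V$ to a family supported in $T'$.

\smallskip
\emph{Step 4: Engulfing.}
Triangulate $U_{L-1}$ so that $T'$ is a regular neighborhood of a polyhedron $K$ of dimension at most $2$. We use Zeeman's engulfing lemma (see \cite{MZ}): if a compact polyhedron of dimension $a\leq d-3$ is null-homotopic in the interior of a PL $d$-manifold, then it lies in a polyhedron there which collapses to dimension at most $2a-d+2$. So $K$ lies in a polyhedron $K'\subset\inte V_{\ell+1}$ which collapses to a polyhedron $K''$ of dimension at most $1$. Since $K''$ is null-homotopic in $\inte V_{\ell+2}$ and $d\geq5$, it lies in an embedded cone by general position, and hence in a ball. By the uniqueness of regular neighborhoods, first $K'$ and then $T'$ lie in a ball in $\inte V_{\ell+2}$. The Alexander trick in this ball deforms the family to the identity.
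\end{proof}

\section{Truncation of small homeomorphisms}\label{section:truncation}

Throughout this section, $r\colon N\to X$ is a resolution with $\dim N\geq5$. We embed $X$ into $\IR^n$ and use the maximum norm. For $h\in\Homeo(N)$, a subset $A\subset\IR^n$ and $a>0$ let
\begin{align*}
\Vert h\Vert&=\max_{z\in N}\vert rh(z)-r(z)\vert,\\
N(A,a)&=\{z\in N;\;\dist(r(z),A)\leq a\},\\
G(A,a)&=\{h\in\Homeo(N);\;\Vert h\Vert<a\text{ and }h=\id\text{ outside }N(A,a)\}.
\end{align*}
The set $G(A,a)$ is closed under inversion, and $G(A,a)\,G(A,b)\subset G(A,a+b)$. By a \emph{$j$-plane} we mean a subset of $\IR^n$ obtained by fixing the coordinates $x_{j+1},\dots,x_n$. Theorem \ref{intro:contractible}(i) is the case $j=n$ of the following result.

\begin{proposition}\label{prop:planes}
Let $\Pi$ be a $j$-plane. For all $k\geq0$ and $\eps>0$ there is $0<\delta\leq\eps$ such that every map from a compact polyhedron of dimension at most $k$ to $G(\Pi,\delta)$ is homotopic in $G(\Pi,\eps)$ to the constant map with value $\id$.
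\end{proposition}

The proof is by induction on $j$. To prepare the inductive step, let $j\geq1$ and $t\in\IR$, and consider the $(j-1)$-plane $\Lambda=\Lambda_t=\{x\in\Pi;\;x_j=t\}$. With $\lambda(z)=r(z)_j-t$ we have
\[\dist(r(z),\Lambda)=\max\{\dist(r(z),\Pi),\vert\lambda(z)\vert\}.\]
For a homeomorphism $h$ define the (usually discontinuous) function
\[h^\flat(z)=\begin{cases}h(z),&\lambda(z)<0,\\ z,&\lambda(z)\geq0.\end{cases}\]

Suppose that $h\in G(\Pi,\delta)$. Near any point outside $N(\Lambda,\delta)$ the function $h^\flat$ agrees with $h$ or with the identity, and at such a point $(h\inv)^\flat h^\flat(z)=z$. Indeed, either $z\notin N(\Pi,\delta)$ and everything is the identity near $z$, or $\vert\lambda(z)\vert>\delta$ and $\lambda(h(z))$ has the same sign as $\lambda(z)$. Thus $h^\flat$ restricts to an open embedding of $N-N(\Lambda,\delta)$, which depends continuously on $h\in G(\Pi,\delta)$.

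\begin{definition}
An \emph{$\eps$-truncation} of $h$ along $\Lambda$ is a homeomorphism $g$ of $N$ such that $\Vert g\Vert<\eps$ and $g=h^\flat$ outside $N(\Lambda,\eps)$.
\end{definition}

The following properties of an $\eps$-truncation $g$ of $h$ are immediate:
\begin{enumerate}[(a)]
\item If $g'$ is another one, then $g\inv g'\in G(\Lambda,2\eps)$.
\item If $u\in G(\Lambda,\eps')$, then $gu$ is an $(\eps+\eps')$-truncation of $h$.
\item If $h\in G(\Pi,\eps)$, then $g\in G(\Pi,\eps)$.
\end{enumerate}

\begin{lemma}\label{lem:single}
For every $\eps>0$ there is $\delta>0$ such that every $h\in G(\Pi,\delta)$ has an $\eps$-truncation along $\Lambda$.
\end{lemma}

\begin{proof}
Put $a=\eps/8$ and $N_i=N(\Lambda,ia)$. Let $r'\colon N\to X'$ be the quotient map which collapses exactly those point inverses of $r$ that lie in $N_4$. The space $X'$ is compact and metrizable. It is the union of a closed copy of $r(N_4)$ and of the manifold $N-N_4$, so it is finite-dimensional. By Fact \ref{fact:celllike}, $r'$ is a resolution. Note that $r$ factors through $r'$, and that $X'$ depends on neither $\delta$ nor $h$. Below, ``small'' means bounded by a quantity which is independent of $h$ and tends to zero with $\delta$.

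By Fact \ref{fact:celllike}(ii) there is a homotopy $H_s$ from $H_0=h$ to $H_1=\id$ which is stationary outside $N(\Pi,\delta)$ and whose tracks are small in $X$. Choose $\chi\colon N\to[0,1]$ with $\chi=0$ where $\lambda\leq-a$ and $\chi=1$ where $\lambda\geq a$. Put $u(z)=H_{\chi(z)}(z)$, and construct $v$ from $h\inv$ in the same way. Then $ru$ and $rv$ are at small distance from $r$. For sufficiently small $\delta$ we have
\[u=h^\flat,\quad v=(h\inv)^\flat\quad\text{outside }N_1,\qquad uv=vu=\id\quad\text{outside }N_2.\]
Again by Fact \ref{fact:celllike}(ii), the maps $uv$ and $vu$ are homotopic to the identity by homotopies which are stationary outside $N_2$ and whose tracks are small in $X$. The non-constant tracks lie in $N_3$, and their images under $u$ lie in $N_4$. But a subset of $N_4$ which is small in $X$ is also small in $X'$. Since $r'$ is cell-like, it follows that $r'u\colon N\to X'$ is a $\delta'$-equivalence with $\delta'$ small. Proposition \ref{prop:approximation}, applied to $r'$, gives a homeomorphism $g_1$ of $N$ such that $r'g_1$ is at small distance from $r'u$. In particular $\Vert g_1\Vert$ is small.

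It remains to make $g_1$ equal to $u$ away from $\Lambda$. Let $U=N-N_5$, and let $C\subset U$ be the closure of $N-N_6$. The map $e=g_1v\vert_U$ is an embedding. As $uv=\id$ on $U$, the map $r'e$ is at small distance from $r'\vert_U$. Every point of the compact set $\bar U$ is a full point inverse of $r'$. So, by compactness, $e$ is at small distance from the inclusion in the metric of $N$. By Fact \ref{fact:EK} there is a homeomorphism $w$ at small distance from the identity with $w=e$ on $C$.

Put $g=w\inv g_1$. Then $\Vert g\Vert$ is small. If $z\notin N_8$, then $u(z)\in C$ and $z=vu(z)$, so that
\[g(z)=w\inv e(u(z))=u(z)=h^\flat(z).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:family}
Suppose that Proposition \ref{prop:planes} holds for $\Lambda$. Then for all $k\geq0$ and $\eps>0$ there is $\delta>0$ such that every family $h\colon P\to G(\Pi,\delta)$, where $P$ is a compact polyhedron of dimension at most $k$, admits a continuous family of $\eps$-truncations along $\Lambda$.
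\end{lemma}

\begin{proof}
Put $\eps_k=\eps$. Choose $\eps_{k-1},\dots,\eps_0$ successively such that $\eps_{a-1}\leq\eps_a/4$ and every map $S^{a-1}\to G(\Lambda,2\eps_{a-1})$ extends to a map $D^a\to G(\Lambda,\eps_a/2)$. By Lemma \ref{lem:single} there is $\delta\leq\eps_0/2$ such that all elements of $G(\Pi,\delta)$ have $\eps_0/2$-truncations.

We first observe that continuous $\eps_0$-truncations exist locally on $P$. Let $g$ be an $\eps_0/2$-truncation of $h_{y_0}$. Let $U=N-N(\Lambda,\eps_0/2)$, and let $C$ be the closure of $N-N(\Lambda,\eps_0)$. The embeddings $e_y=g\inv h_y^\flat\vert_U$ depend continuously on $y$, and $e_{y_0}$ is the inclusion. With $w$ as in Fact \ref{fact:EK}, the homeomorphism $g\,w(e_y)$ is an $\eps_0$-truncation of $h_y$ for $y$ near $y_0$.

So we may triangulate $P$ in such a way that over each closed simplex $\tau$ there is a continuous $\eps_0$-truncation $g^\tau$. We construct a continuous $\eps_a$-truncation $g$ over the $a$-skeleton by induction, the case $a=0$ being clear. If $\tau$ is an $a$-simplex, then $(g^\tau)\inv g$ maps $\partial\tau$ to $G(\Lambda,2\eps_{a-1})$, by (a). Extend it to $u\colon\tau\to G(\Lambda,\eps_a/2)$. By (b), the family $g^\tau u$ is an $\eps_a$-truncation over $\tau$, and it extends $g$.
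\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:planes}]
Let $j=0$, so that $\Pi=\{x\}$. If $x\notin X$, then $G(\Pi,\delta)$ is trivial for small $\delta$. Otherwise let $L$ be as in Proposition \ref{prop:local}. Since $X$ is locally contractible, $x$ has open neighborhoods $O_0\subset\dots\subset O_L$ in $X$, all within distance $\eps/3$ of $x$, such that the inclusions are null-homotopic. By Fact \ref{fact:celllike}(i) the inclusions between the sets $U_i=r\inv(O_i)$ are null-homotopic as well. Choose $\delta$ with $N(\Pi,\delta)\subset U_0$. Every homeomorphism supported in $U_L$ lies in $G(\Pi,\eps)$, so the claim follows from Proposition \ref{prop:local}.

Now let $j\geq1$, and suppose that the statement holds for all $(j-1)$-planes. For $s\in\IR$ let $\delta(s)$ be the number which it provides for $\Lambda_s$, $k$ and $\eps/2$. By compactness there are numbers $t_0<\dots<t_m$ and $s_1,\dots,s_m$ such that $t_0<x_j<t_m$ for all $x\in X$, and
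\[[t_{i-1},t_i]\subset[s_i-\delta(s_i)/2,\;s_i+\delta(s_i)/2].\]
Let $\gamma$ be the least of the numbers $\eps/2$ and $\delta(s_i)/2$. By Lemma \ref{lem:family} there is $\delta\leq\gamma$ such that any family $h\colon P\to G(\Pi,\delta)$, with $\dim P\leq k$, has continuous $\gamma$-truncations $g_i$ along $\Lambda_{t_i}$ for all $i$. We may take $g_0=\id$ and $g_m=h$. By (c), each $g_i$ takes values in $G(\Pi,\gamma)$.

We claim that $g_{i-1}\inv g_i$ takes values in $G(\Lambda_{s_i},\delta(s_i))$. Its norm is less than $2\gamma\leq\delta(s_i)$. Let $z\notin N(\Lambda_{s_i},\delta(s_i))$. If $z\notin N(\Pi,\gamma)$, then both $g_{i-1}$ and $g_i$ fix $z$. Otherwise $r(z)_j$ lies outside $[t_{i-1}-\gamma,t_i+\gamma]$. To the left of this interval both send $z$ to $h(z)$, and to the right of it both fix $z$. This proves the claim.

By the choice of $\delta(s_i)$, the family $g_{i-1}\inv g_i$ is homotopic to the identity in $G(\Lambda_{s_i},\eps/2)$. Multiplying by $g_{i-1}$, we obtain a homotopy from $g_i$ to $g_{i-1}$ in
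\[G(\Pi,\gamma)\,G(\Lambda_{s_i},\eps/2)\subset G(\Pi,\eps).\]
The concatenation of these $m$ homotopies joins $h$ to the identity in $G(\Pi,\eps)$.
\end{proof}

\section{The resolution result}\label{section:resolution}

The goal of this section is to prove Theorems \ref{intro:simultaneous} and \ref{intro:contractible}(ii). We build approximate solutions one skeleton at a time and pass to a limit, in the manner of Michael's selection theorem and of Dyer--Hamstrom \cite{DH}.

Let $p\colon E\to B$ be a fibration between compact ENRs. Embed $E$ into $\IR^n$, and write $X_b=p\inv(b)\subset\IR^n$. As $B$ is metrizable, $p$ has a regular lifting function, i.e.\ one which lifts constant paths to constant paths. Consequently the compact set $\{(p(e),e);\;e\in E\}$ has an open neighborhood $\Omega\subset B\times\IR^n$ on which there is a map
\begin{equation}\label{eq:retraction}
\Omega\to E,\quad(b,x)\mapsto R_b(x)\in X_b,\qquad\text{with }R_b(x)=x\text{ for }x\in X_b.
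\end{equation}
To construct it, retract $x$ to a point $e\in E$, join $p(e)$ to $b$ by a path in the ENR $B$ which depends continuously on its endpoints and is constant if they agree, and lift this path starting at $e$.

In particular the fibers are ENRs. By compactness, if $b'$ is close to $b$, then $R_b\colon X_{b'}\to X_b$ is defined and moves points little, uniformly in $b$. It is then a $\gamma$-equivalence, where $\gamma$ tends to zero with $\dist(b,b')$. An inverse is $R_{b'}$, and the homotopies are obtained by retracting straight lines.

From now on suppose that all fibers are resolvable homology $d$-manifolds, $d\geq5$. For maps to $\IR^n$, we write $\vert\cdot\vert$ for the supremum norm.

\begin{definition}
A \emph{$\delta$-resolution at $b\in B$} is a map $f\colon N\to\IR^n$ from a closed $d$-manifold such that $\vert f-r'\vert<\delta$ for some resolution $r'\colon N\to X_{b'}$ with $\dist(b,b')<\delta$.

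Let $\beta\colon P\to B$ be a map from a compact polyhedron. A \emph{$\delta$-resolution along $\beta$} is a bundle $\hat E\to P$ of closed $d$-manifolds, together with a map $f\colon\hat E\to\IR^n$ whose restriction to the fiber over each $y\in P$ is a $\delta$-resolution at $\beta(y)$.
\end{definition}

Given maps $f_1$ and $f_2$ to $\IR^n$, the \emph{error} of a homeomorphism $u$ from the domain of $f_1$ to the domain of $f_2$ is $\vert f_2u-f_1\vert$.

\begin{lemma}\label{lem:uniform}
For all $k\geq0$ and $\eps>0$ there is $\delta>0$ such that the following holds for every $b\in B$ and any two $\delta$-resolutions $f_1\colon N_1\to\IR^n$ and $f_2\colon N_2\to\IR^n$ at $b$.
\begin{enumerate}[(i)]
\item There is a homeomorphism $N_1\to N_2$ of error less than $\eps$.
\item For $1\leq a\leq k$, every $S^{a-1}$-family of homeomorphisms $N_1\to N_2$ of error less than $\delta$ extends to a $D^a$-family of error less than $\eps$.
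\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b_0\in B$ and a resolution $r\colon N\to X_{b_0}$. As $B$ is compact, it is enough to find $\delta$ which works for all $b$ with $\dist(b,b_0)<\delta$. Let $\delta_0$ be the number given by Theorem \ref{intro:contractible}(i) for $r$, $k$ and $\eps/2$. Put $\eta=\min\{\delta_0,\eps\}/4$.

For such $b$, the map $f_i$ is $\delta$-close to a resolution $r_i$ of a fiber over a point within $2\delta$ of $b_0$. The composite $R_{b_0}r_i\colon N_i\to X_{b_0}$ is then a $\gamma$-equivalence which is $\gamma$-close to $f_i$, where $\gamma$ tends to zero with $\delta$. So if $\delta<\eta$ is sufficiently small, Proposition \ref{prop:approximation} yields homeomorphisms $g_i\colon N_i\to N$ with $\vert rg_i-f_i\vert<\eta$.

For any homeomorphism $u\colon N_1\to N_2$, the error of $u$ differs from $\Vert g_2ug_1\inv\Vert$ by less than $2\eta$. Thus (i) holds with $u=g_2\inv g_1$. In (ii), the family $g_2ug_1\inv$ has norm less than $\delta+2\eta<\delta_0$. It extends over $D^a$ with norm less than $\eps/2$, and the corresponding extension of $u$ has error less than $\eps/2+2\eta\leq\eps$.
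\end{proof}

\begin{lemma}\label{lem:comparison}
For all $k\geq0$ and $\eps>0$ there is $0<\delta\leq\eps$ with the following property. Let $(P,Q)$ be a compact polyhedral pair with $\dim P\leq k$, and let $(\hat E_1,f_1)$ and $(\hat E_2,f_2)$ be $\delta$-resolutions along $\beta\colon P\to B$. Then every bundle isomorphism $\hat E_1\vert_Q\to\hat E_2\vert_Q$ of error less than $\delta$ extends to a bundle isomorphism $\hat E_1\to\hat E_2$ of error less than $\eps$.
\end{lemma}

\begin{proof}
Put $\eps_k=\eps$. Choose $\eps_{k-1},\dots,\eps_{-1}$ successively such that $\eps_{a-1}\leq\eps_a/4$ and such that Lemma \ref{lem:uniform} holds with $(\eps_a/2,3\eps_{a-1})$ in place of $(\eps,\delta)$. Let $\delta=\eps_{-1}$. Triangulate $(P,Q)$ so finely that over each simplex both bundles have trivializations in which $f_1$ and $f_2$ vary by less than $\delta$ from fiber to fiber.

We extend the isomorphism over the $a$-skeleton with error less than $\eps_a$. For $a=0$ use Lemma \ref{lem:uniform}(i). Let $\tau$ be an $a$-simplex not in $Q$, with $a\geq1$, and let $v$ be a vertex of $\tau$. In the trivializations, the isomorphism over $\partial\tau$ is a family of homeomorphisms between the fibers over $v$. Its error with respect to the maps on these fibers is less than $\eps_{a-1}+2\delta\leq3\eps_{a-1}$. By Lemma \ref{lem:uniform}(ii) it extends over $\tau$ with error less than $\eps_a/2$. The error with respect to $f_1$ and $f_2$ is then less than $\eps_a/2+2\delta\leq\eps_a$.
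\end{proof}

\begin{lemma}\label{lem:existence}
For every map $\beta\colon P\to B$ from a compact polyhedron and every $\delta>0$ there is a $\delta$-resolution along $\beta$.
\end{lemma}

\begin{proof}
Let $k=\dim P$ and $\delta_k=\delta$. Let $\delta_{a-1}\leq\delta_a$ be the number given by Lemma \ref{lem:comparison} for $\eps=\delta_a$. Triangulate $P$ so that the image under $\beta$ of each simplex has diameter less than $\delta_0$. For each vertex $v$ choose a resolution $r_v\colon N_v\to X_{\beta(v)}$. This is a $\delta_0$-resolution over the $0$-skeleton.

Suppose that $(\hat E,f)$ is a $\delta_{a-1}$-resolution over the $(a-1)$-skeleton. Let $\tau$ be an $a$-simplex and $v$ one of its vertices. The product $\tau\times N_v$, with the map $r_v$ on each fiber, is a $\delta_0$-resolution over $\tau$. By Lemma \ref{lem:comparison} there is a bundle isomorphism $u\colon\partial\tau\times N_v\to\hat E\vert_{\partial\tau}$ with $\vert fu-r_v\vert<\delta_a$. Extend the bundle over $\tau$ by attaching $\tau\times N_v$ along $u$. Extend $f$ by interpolating linearly between $fu$ over $\partial\tau$ and $r_v$ over the barycenter. On each fiber over $\tau$ the resulting map is $\delta_a$-close to $r_v$. So we obtain a $\delta_a$-resolution over the $a$-skeleton.
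\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:simultaneous}]
Choose a compact polyhedron $P\supset B$ with a retraction $\beta\colon P\to B$. Let $\delta_i$ be the number given by Lemma \ref{lem:comparison} for $k=\dim P$ and $\eps=2^{-i}$; we may assume that the $\delta_i$ decrease. Choose $\delta_i$-resolutions $(\hat E_i,f_i)$ along $\beta$. There are bundle isomorphisms $\hat E_i\to\hat E_{i+1}$ of error less than $2^{-i}$. Use them to identify all $\hat E_i$ with $\hat E_1$. Then the maps $f_i$ converge uniformly to a map $f\colon\hat E_1\to\IR^n$.

Let $N$ be the fiber over $b\in B$. The restriction $f\vert_N$ is a uniform limit of resolutions $r_i\colon N\to X_{b_i}$ with $b_i\to b$. So it is also the limit of the maps $R_br_i\colon N\to X_b$, which are $\gamma_i$-equivalences with $\gamma_i\to0$. Hence $f\vert_N\colon N\to X_b$ is an $\eps$-equivalence for every $\eps$, and it is cell-like by Fact \ref{fact:celllike}. Thus $\hat E=\hat E_1\vert_B$ and $\rho=f\vert_{\hat E}$ have the required properties.

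For uniqueness, pull back the two given diagrams along $\beta$. The pull-backs are $\delta$-resolutions along $\beta$ for every $\delta>0$. Apply Lemma \ref{lem:comparison} with $Q=\emptyset$, and restrict the isomorphism to $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:contractible}(ii)]
Let $a\geq0$, and let $f\colon D^a\to\Res(N,X)$ and $h\colon\partial D^a\to\Homeo(N)$ be maps with $rh=f$ on $\partial D^a$. We have to deform $f$, relative to $\partial D^a$, to a family $rh^1$ where $h^1$ extends $h$.

We use Lemma \ref{lem:comparison} for the fibration $X\to *$. Let $\delta_i$ be the number it gives for $k=a+1$ and $\eps=1/i$, again chosen to be decreasing. The product $D^a\times N$, with either of the maps $f$ and $r$, is a $\delta$-resolution for every $\delta$. So $h$ has extensions $h^i\colon D^a\to\Homeo(N)$ with $\vert rh^i-f\vert<\delta_i$. Now apply the Lemma to $D^a\times[i,i+1]$ relative to its boundary. It shows that $h^i$ and $h^{i+1}$ are joined, relative to $\partial D^a$, by a homotopy $h^t$ with $\vert rh^t-f\vert<1/i$. The families $rh^t$, $t\in[1,\infty)$, consist of cell-like maps and converge uniformly to $f$ as $t\to\infty$. This is the required deformation.
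\end{proof}

\section{Fibrations between manifolds}\label{section:manifolds}

To apply Theorem \ref{intro:simultaneous} we need to know that the fibers are resolvable. An ENR is a \emph{homology $d$-manifold} if its local homology groups are those of $\IR^d$.

\begin{fact}[{\cite{Quinn87}}]\label{fact:index}
A connected ENR homology manifold $X$ has an index $I(X)\in1+8\IZ$. It does not change on passing to a non-empty connected open subset, it is multiplicative under products, and it equals $1$ for manifolds. If $X$ is compact of dimension at least five, then $X$ has a resolution if and only if $I(X)=1$.
\end{fact}

\begin{proposition}\label{prop:fibers}
Let $p\colon M\to B$ be a fibration between closed connected manifolds, and let $d=\dim M-\dim B\geq5$. Then every fiber of $p$ is a resolvable homology $d$-manifold.
\end{proposition}

\begin{proof}
Let $E'\to\IR^a$ be the pull-back of $p$ along any map $\IR^a\to B$. By \eqref{eq:retraction}, $E'$ is a retract of an open subset of $\IR^a\times\IR^n$, so it is an ENR. Let $X$ be its fiber over $y\in\IR^a$. Lifting straight lines by a regular lifting function gives a fiber homotopy equivalence $E'\simeq X\times\IR^a$ in which all maps and homotopies are the identity over $y$. These maps and homotopies preserve the complement of each point $e\in X$. Hence
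\begin{equation}\label{eq:localhomology}
H_*(E',E'-e)\cong H_{*-a}(X,X-e).
\end{equation}
Applied to a chart of $B$, this shows that all fibers are homology $d$-manifolds, which is Raymond's result \cite{Raymond}. Then \eqref{eq:localhomology} shows that every such pull-back $E'$ is a homology manifold.

Now let $b\in B$, and choose a chart $\IR^k\subset B$ in which $b=0$. Let $E'$ be the pull-back of $p$ along
\[\IR^k\times\IR\to B,\qquad(v,t)\mapsto\max\{t,0\}\cdot v.\]
The part of $E'$ where $t>0$ is homeomorphic to the manifold $p\inv(\IR^k)\times(0,\infty)$. By path lifting it meets every component of $E'$, so every component has index $1$. The part where $t<0$ is $X_b\times\IR^k\times(-\infty,0)$. By Fact \ref{fact:index}, every component of $X_b$ has index $1$ and therefore has a resolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
By Proposition \ref{prop:fibers} and Theorem \ref{intro:simultaneous} there are a bundle $q\colon\hat E\to B$ of closed $d$-manifolds and a cell-like map $\rho\colon\hat E\to M$ with $p\rho=q$. Both $\hat E$ and $M$ are closed manifolds of the same dimension, which is at least five. By Siebenmann's theorem \cite{Siebenmann} there is a homotopy $\rho_t\colon\hat E\to M$ such that $\rho_0=\rho$ and $\rho_t$ is a homeomorphism for $t>0$. (This also follows from Proposition \ref{prop:approximation} and the case $a=0$ of the proof of Theorem \ref{intro:contractible}(ii).)

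For $t>0$ put $p_t=q\rho_t\inv$. This is the projection of a bundle of closed manifolds. Since $p_t\rho_t=p\rho$, the distance from $p_t$ to $p$ equals the distance from $p\rho$ to $p\rho_t$, which tends to zero with $t$. So $p_0=p$ completes the $p_t$ to a homotopy.
\end{proof}

\end{document}
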